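\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Tor{\mathbb T}
\def\Exp{\mathbb E}
\def\Prob{\mathbb P}
\def\Tr{{\rm Tr}\,}
\def\tr{{\rm tr}\,}
\def\op{{\rm op}}
\def\HS{{\rm HS}}
\def\Fin{F^{\rm in}}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cQ{\mathcal Q}
\def\cV{\mathcal V}
\def\fS{\mathfrak S}
\def\tF{\widetilde F}
\def\ta{\widetilde a}
\def\tphi{\widetilde\phi}
\def\conv{\rightsquigarrow}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\parskip=6pt

\title[Large deviations for a Fermi gas in a random medium]
{Large deviations and entanglement for a Fermi gas in a weakly disordered random medium}
\author{Claude}
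\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fluctuations around the Boltzmann limit for non-interacting lattice fermions in a weak static random potential, in dimensions $d\geq3$. For almost every potential, and on arbitrary kinetic time intervals, we prove a large deviation principle for repeated measurements of the occupation numbers of phase space cells. The rate is given by the action of the Boltzmann--Langevin theory, and it contains the Pauli factors which cancel in the Boltzmann equation. We also derive the fluctuating Boltzmann equation, and we determine the entanglement entropy of every macroscopic region to leading order. For small regions it reduces to Boltzmann's entropy.
\end{abstract}

\maketitle

\section{Introduction}

We derive the theory of fluctuations and large deviations around the Boltzmann equation from the Schr\"odinger dynamics of a disordered Fermi gas. Our starting point is the work of Chen and Sasaki \cite{CS}, who showed that the averaged state of a homogeneous gas becomes quasifree in the kinetic limit. Their argument has two steps. The Hamiltonian is quadratic, so that for each potential, many-body expectations are determinants of one-particle quantities. These quantities are self-averaging, so that the average can be moved inside the determinant. In \cite{CS} the determinants have a fixed size. Here we apply the same idea to determinants whose size is the volume. They govern exponentially rare events, and the entropy of macroscopic regions.

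The particles move on a discrete torus of side $L$, with the Anderson Hamiltonian $H=E(\hat p)+\eta V$. We take $\eta^2=g/L$ with $g>0$ fixed, and use the macroscopic variables $(T,X)=(t/L,x/L)$. The mean phase space density then obeys
\begin{equation}\label{eq-Boltz}
(\partial_T+v(p)\cdot\nabla_X)F=2\pi g\int dq\,\delta(E(p)-E(q))\,\big(F(X,q)-F(X,p)\big),
\end{equation}
where $v=\nabla E$. Limits of this kind go back to Spohn \cite{Sp} and Erd\H os and Yau \cite{EY}; see \cite{Ch1,Ch2} for the lattice and for self-averaging. Diffusion beyond the kinetic scale is proved in \cite{ESY,BDH}, and absolutely continuous spectrum has been announced in \cite{OA}. For interacting gases, see the recent papers \cite{AHLT,MNST}.

Equation \eqref{eq-Boltz} shows no trace of the Pauli principle. Kogan and Shul'man \cite{KS} predicted that the fluctuations do. In their Boltzmann--Langevin theory, collisions $p\to q$ are independent random events with a rate proportional to $F(p)(1-F(q))$. This picture is a standard tool in the theory of electronic noise, and it was extended to full counting statistics in \cite{PJSB}. Deriving it from the Hamiltonian dynamics has, to our knowledge, remained an open problem. Once the potential is fixed, the evolution is unitary and contains no noise. A Slater determinant remains a Slater determinant, and its entropy remains zero.

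We solve this problem on the kinetic scale. For almost every potential, the probability of measuring a prescribed history of occupation numbers is exponentially small in $L^d$. The rate is the classical action associated with the Hamiltonian
\[
2\pi g\int dX\,dp\,dq\;\delta(E(p)-E(q))\,F(X,p)\,(1-F(X,q))\,\big(e^{\phi(X,q)-\phi(X,p)}-1\big).
\]
There is no restriction on the kinetic time or on the size of the deviation, and pure initial states are allowed. We then show that the fluctuations of order $L^{d/2}$ are those of the Boltzmann--Langevin equation. Finally, the same action determines the entanglement entropy of macroscopic regions, and the entropy production in \eqref{eq-Boltz} equals the mutual information among small cells.

The closest rigorous results are classical. Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} obtained the fluctuating Boltzmann equation and large deviations for hard spheres, for a short kinetic time. We follow them in characterizing the generating function by a Hamilton--Jacobi equation. Stochastic particle models were treated earlier by Rezakhanlou \cite{Re}. On the quantum side, the physics literature contains a detailed theory for fermions whose hopping amplitudes are white noise in time \cite{BJ}. Its link with free probability is developed in \cite{HB,Be}, and its relation to classical exclusion in \cite{CRD,ABJSW,Mc}. For the static Anderson model, the evidence we know of is numerical or field theoretic \cite{HJ,RB}.

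The determinants involve products of arbitrarily many forward and backward propagators, which \eqref{eq-Boltz} does not control. Our main step is to show that the Anderson propagator converges to a free unitary Brownian motion with amalgamation over the functions on phase space. A non-crossing structure in the weak coupling limit of the Anderson model was noted at the level of diagrams in \cite{ALM}. To control the full propagator, we combine three tools:
\begin{itemize}
\item the noncommutative Khintchine inequality, used for this model by Black, Drogin and Hern\'andez \cite{BDH};
\item the reduction of all crossing graphs to a single four-linear form, an idea from \cite{Tr,BBvH};
\item a second order time discretization, as in the theory of rough paths \cite{Ly,CD}.
\end{itemize}
The bound on the four-linear form, Lemma \ref{lm-cross}, is the estimate specific to our problem. Only graphs of bounded order are needed.

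\section{Definition of the model}

Fix $d\geq3$ and $g>0$. Let $\Lambda_L=(\Z/L\Z)^d$ and $\Tor^d=(\R/2\pi\Z)^d$. The operator $f(\hat p)$ on $\ell^2(\Lambda_L)$ multiplies $e^{ip\cdot x}$ by $f(p)$, for $p\in\Lambda_L^*=\frac{2\pi}L\Lambda_L$. We set
\[
H=H_0+\eta V,\qquad H_0=E(\hat p),\qquad E(p)=\sum_{j=1}^d\cos p_j,\qquad \eta^2=\frac gL,
\]
and $U_t=e^{-itH}$. Here $V$ is multiplication by independent standard Gaussian variables $\omega_x$. The potentials for different $L$ may be coupled in any way. On the fermionic Fock space, $d\Gamma(A)$ and $\Gamma(A)$ denote the additive and the multiplicative second quantization of $A$. The many-body evolution is $\Gamma(U_t)$.

We write $\tr=L^{-d}\Tr$ and $\|A\|_r=(\Exp\,\tr|A|^r)^{1/r}$. The operator norm is $\|A\|$, and $\|A\|_\HS$ is the unnormalized Hilbert--Schmidt norm. Constants do not depend on $L$.

The phase space $Z=(\R/\Z)^d\times\Tor^d$ has points $z=(X,p)$ and carries normalized Lebesgue measure. We put $\langle a,a'\rangle=\int_Zaa'$ and $\alpha_Ta(X,p)=a(X+Tv(p),p)$. Let $\fS$ be the algebra of finite sums
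\[
a=\sum_{\xi\in2\pi\Z^d}e^{i\xi\cdot X}a_\xi(p),\quad a_\xi\in C(\Tor^d),\qquad\text{and let}\quad
\op(a)=\sum_\xi e^{i\xi\cdot x/L}a_\xi(\hat p).
\]
We have $f(\hat p)e^{i\xi\cdot x/L}=e^{i\xi\cdot x/L}f(\hat p+\xi/L)$. Hence, up to errors that vanish in operator norm as $L\to\infty$, the map $\op$ preserves products and adjoints, and
\begin{equation}\label{eq-Egorov}
e^{iLTH_0}\op(a)e^{-iLTH_0}=\op(\alpha_Ta)+o(1).
\end{equation}
Also, $\tr\op(a)\to\int_Za$. A deterministic family $A=A_L$, bounded in operator norm, \emph{has the symbol} $a\in L^\infty(Z)$ if
\[
\inf_{a'\in\fS}\Big(\limsup_{L\to\infty}\|A_L-\op(a')\|_2+\|a-a'\|_{L^2}\Big)=0 .
\]

The initial state $\rho_0$ is deterministic, gauge invariant and quasifree. Its one-particle density matrix $0\leq\gamma_0\leq1$ is assumed to have a symbol $\Fin$. This includes local Gibbs states, and Slater determinants for which $\Fin$ is an indicator function. We will use the standard identity (see \cite{Kl})
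\begin{equation}\label{eq-det}
\rho_0(\Gamma(A))=\det\big(1-\gamma_0+\gamma_0^{1/2}A\gamma_0^{1/2}\big).
\end{equation}

Next we describe the measurements. Fix times $0\leq T_1<\dots<T_n$. For each $j$, let $C_{j1},\dots,C_{jm}\subset Z$ be disjoint cells, and let $P_{j1},\dots,P_{jm}$ be mutually orthogonal projections with the symbols $1_{C_{jk}}$. For example, one may cut the torus into macroscopic cubes, and project onto those plane waves of a cube whose momenta lie in a given box. At time $LT_j$, the commuting observables $d\Gamma(P_{jk})$ are measured. Let $\Pi_j(\mathbf N)$ be their joint spectral projection for the values $N_{j1},\dots,N_{jm}$. The outcome $\mathbf N=(N_{jk})$ has the probability
\[
\Prob_\omega(\mathbf N)=\rho_0(\mathcal W^*\mathcal W),\qquad
\mathcal W=\Pi_n(\mathbf N)\,\Gamma(U_{L(T_n-T_{n-1})})\cdots\Pi_1(\mathbf N)\,\Gamma(U_{LT_1}).
\]

Finally, we introduce the collision operators
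\[
\cK a(X,p)=2\pi g\int dq\,\delta(E(p)-E(q))\,a(X,q),\qquad \nu=\cK1,\qquad\cQ=\cK-\nu .
\]
The law of $E(q)$ has the Fourier transform $J_0(u)^d$, which is integrable. Thus $\nu(p)$ is continuous, and $\cK$ is bounded on every $L^r(Z)$. Let $\sigma$ be the symmetric measure on $Z\times Z$ defined by $\int\sigma(dz,dz')\,a(z)a'(z')=\langle a,\cK a'\rangle$.

\section{Statement of the main results}

\subsection{Large deviations}
For $0\leq F\leq1$ and real $\phi\in L^\infty(Z)$, let
\[
\cH(F,\phi)=\int\sigma(dz,dz')\,F(z)\,(1-F(z'))\,\big(e^{\phi(z')-\phi(z)}-1\big).
\]
A \emph{path} is a family $0\leq F_T\leq1$, $T\in[0,T_n]$, such that $\tF_T=\alpha_TF_T$ is the indefinite integral of an integrable $L^1(Z)$-valued function. We write $DF_T=\alpha_{-T}\partial_T\tF_T$ for $(\partial_T+v\cdot\nabla_X)F_T$. The action of the path is
\begin{align*}
\cI(F)={}&\int_Z\Big(F_0\log\frac{F_0}{\Fin}+(1-F_0)\log\frac{1-F_0}{1-\Fin}\Big)\\
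&+\int_0^{T_n}\sup_{\phi\in L^\infty}\big\{\langle\phi,DF_T\rangle-\cH(F_T,\phi)\big\}\,dT .
\end{align*}
It is nonnegative, and it vanishes exactly for the solution of \eqref{eq-Boltz} with initial value $\Fin$. Let $\mathbf m(F)$ be the array of the cell masses $\int_{C_{jk}}F_{T_j}$.

\begin{theorem}\label{thm-1}
For almost every potential, and all $\lambda\in\R^{nm}$,
\begin{equation}\label{eq-main}
\lim_{L\to\infty}\frac1{L^d}\log\sum_{\mathbf N}\Prob_\omega(\mathbf N)\,e^{\lambda\cdot\mathbf N}
=\Psi(\lambda):=\max_F\big\{\lambda\cdot\mathbf m(F)-\cI(F)\big\}.
\end{equation}
The function $\Psi$ is smooth. Under $\Prob_\omega$, the variables $L^{-d}\mathbf N$ satisfy a large deviation principle with speed $L^d$. The rate function is the Legendre transform $\Psi^*$, and it equals the lower semicontinuous envelope of
\[
\mathbf a\mapsto\inf\{\cI(F):\mathbf m(F)=\mathbf a\}.
\]
\end{theorem}

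One action thus describes every choice of cells and times, although each measurement disturbs the state. The theorem concerns a fixed typical potential. We make no claim about the averaged law $\Exp\,\Prob_\omega$, to which exponentially rare potentials may contribute.

\subsection{The fluctuating Boltzmann equation}
In the next two theorems no intermediate measurements are made, and $F_T$ is the solution of \eqref{eq-Boltz} with $F_0=\Fin$. Let $A_1,\dots,A_n$ be self-adjoint families with symbols $a_j$, and let $T_1,\dots,T_n\geq0$ be given in any order. We put
\[
\widehat A_j=U_{LT_j}^*A_jU_{LT_j},\qquad
\zeta_j=L^{-d/2}\big(d\Gamma(\widehat A_j)-\Tr\gamma_0\widehat A_j\big),
\]
and $a_{j,S}=e^{(T_j-S)(v\cdot\nabla_X+\cQ)}a_j$. We abbreviate $\delta a=a(z')-a(z)$.

\begin{theorem}\label{thm-2}
For almost every potential, $\tr\gamma_0\widehat A_j\to\langle a_j,F_{T_j}\rangle$, and
\[
\lim_{L\to\infty}\rho_0\big(e^{i\zeta_1}\cdots e^{i\zeta_n}\big)=\exp\Big(-\frac12\sum_{j,k}\mathcal C_{jk}\Big),
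\]
where
\begin{align*}
\mathcal C_{jk}={}&\int_Z\Fin(1-\Fin)\,a_{j,0}\,a_{k,0}\\
&+\int_0^{\min(T_j,T_k)}dS\int\sigma(dz,dz')\,F_S(z)(1-F_S(z'))\,\delta a_{j,S}\,\delta a_{k,S}.
\end{align*}
\end{theorem}

The limit does not depend on the order of the factors. It is the characteristic function of the classical Gaussian field solving $(\partial_T+v\cdot\nabla_X)\zeta=\cQ\zeta+\text{noise}$, with the collision noise of \cite{KS}.

\subsection{Entanglement and the $H$-theorem}
Let $D\subset(\R/\Z)^d$ be Jordan measurable. We denote by $S_{L,T}(D)$ the von Neumann entropy of the state at time $LT$, restricted to the sites with $x/L\in D$. Let $\Psi_{T,D}$ be the function \eqref{eq-main} for the single cell $D\times\Tor^d$ at the single time $T$. Let $h(f)=-f\log f-(1-f)\log(1-f)$.

\begin{theorem}\label{thm-3}
For almost every potential,
\begin{equation}\label{eq-ent}
\lim_{L\to\infty}\frac{S_{L,T}(D)}{L^d}=s_T(D):=\int_0^\infty\frac{\Psi_{T,D}(\lambda)+\Psi_{T,D}(-\lambda)}{4\sinh^2(\lambda/2)}\,d\lambda .
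\end{equation}
If $\mathcal P_k$ is the partition of $(\R/\Z)^d$ into cubes of side $1/k$, then
\begin{equation}\label{eq-H}
\lim_{k\to\infty}\sum_{D\in\mathcal P_k}s_T(D)=\int_Zh(F_T).
\end{equation}
\end{theorem}

The entropy per site of the whole system stays equal to $\int_Zh(\Fin)+o(1)$. By \eqref{eq-H}, the growth of Boltzmann's entropy is therefore exactly the mutual information that builds up among small macroscopic cells.

\section{Proof of Theorem \ref{thm-1}}

All macroscopic times lie in a fixed interval $[0,T_*]$, and $t_*=LT_*$.

\subsection{Reduction to the one-particle problem}\label{ss-red}
For $\vartheta\in[0,2\pi)^{nm}$, let
\[
c_j=\exp\sum_k\Big(\frac{\lambda_{jk}}2+i\vartheta_{jk}\Big)P_{jk},\qquad
W=c_nU_{L(T_n-T_{n-1})}\cdots c_1U_{LT_1}.
\]
The operators $d\Gamma(P_{jk})$ have integer spectrum. Averaging over $\vartheta$ therefore reproduces the spectral projections, and \eqref{eq-det} gives
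\begin{equation}\label{eq-gen}
\sum_{\mathbf N}\Prob_\omega(\mathbf N)e^{\lambda\cdot\mathbf N}=\int\frac{d\vartheta}{(2\pi)^{nm}}\,e^{L^d\Psi_L(\lambda,\vartheta)},
\end{equation}
where
\[
\Psi_L=\tr\log\big(1-\gamma_0+\gamma_0^{1/2}W^*W\gamma_0^{1/2}\big).
\]
The argument of the logarithm lies between $e^{-\sum|\lambda_{jk}|}$ and $e^{\sum|\lambda_{jk}|}$. Hence $\Psi_L$ is locally Lipschitz in $(\lambda,\vartheta)$, uniformly in $L$ and $\omega$.

By Duhamel's formula, $\partial_{\omega_x}U_t$ has trace norm at most $\eta|t|$. It follows that $|\nabla_\omega\Psi_L|^2\leq C\eta^2L^{2-d}=CL^{1-d}$, and Gaussian concentration yields
\begin{equation}\label{eq-conc}
\Prob\big(|\Psi_L-\Exp\Psi_L|>\epsilon\big)\leq2e^{-c\epsilon^2L^{d-1}}.
\end{equation}
The same bound holds for the normalized trace of any fixed product of propagators $U_{\pm LT}$ and bounded deterministic families. By the Borel--Cantelli lemma and equicontinuity, \eqref{eq-main} follows once we prove
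\begin{equation}\label{eq-goal}
\Exp\Psi_L(\lambda,\vartheta)\to\Psi(\lambda)\qquad\text{for all }\lambda,\vartheta .
\end{equation}

We pass to the interaction picture. Let $e_x(s)$ be the projection onto $e^{isH_0}\delta_x$, and $V(s)=\sum_x\omega_xe_x(s)$. For $I=[S,S']$, let
\[
\Omega(I)=e^{iLS'H_0}U_{L(S'-S)}e^{-iLSH_0}.
\]
This is the propagator generated by $\eta V(s)$ on $LI$. With $\widetilde c_j=e^{iLT_jH_0}c_je^{-iLT_jH_0}$,
\begin{equation}\label{eq-W}
W=e^{-iLT_nH_0}\,\widetilde c_n\,\Omega([T_{n-1},T_n])\cdots\widetilde c_1\,\Omega([0,T_1]).
\end{equation}

\subsection{The free propagator}
Let $K(u)=\langle\delta_0,e^{-iuH_0}\delta_0\rangle$, and let $|x|$ be the sup-distance from $0$ in $\Lambda_L$.

\begin{lemma}\label{lm-free}
{\rm(a)} Fix $\xi\in2\pi\Z^d$ and $\ell\in\Z^d$. For $s,s'\in[0,t_*]$, the function
\[
\kappa(s,s')=L^{-d}\sum_{q\in\Lambda_L^*}e^{-isE(q+\xi/L)+is'E(q)+i\ell\cdot q}
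\]
is bounded by $C(1+|s-s'|)^{-3/2}+\epsilon_L(s-s')$, where $\int\epsilon_L\leq CL^{-1/2}$. In particular, $\int_{|u|\leq t_*}|K(u)|\,du\leq C$.

{\rm(b)} The function $\mu(x)=\int_{|u|\leq t_*}|\langle\delta_x,e^{-iuH_0}\delta_0\rangle|^2du$ satisfies $\|\mu\|_{\ell^2}\leq C$, and $\|\mu1_{|x|>R}\|_{\ell^2}\leq CR^{-1/4}$ for $R\geq1$.
\end{lemma}

\begin{proof}
For $t\geq0$ and $k\in\Z$, the Bessel functions obey
\begin{equation}\label{eq-Bessel}
\begin{aligned}
|J_k(t)|&\leq C(1+t)^{-1/4}\big(1+||k|-t|\big)^{-1/4},\\
|J_k(t)|&\leq(e/4)^{|k|}\quad\text{if }|k|\geq2t .
\end{aligned}
\end{equation}
The first bound combines the inequalities $|J_k(t)|\leq C|t^2-|k^2-\frac14||^{-1/4}$ and $|J_k(t)|\leq Ct^{-1/3}$ of \cite{Kr,La}. The second follows from $|J_k(t)|\leq(t/2)^{|k|}/|k|!$.

(a) The sum factorizes over the coordinates. In each factor, the two cosines combine into one cosine of amplitude $t=|u|+O(1)$, where $u=s-s'$. By the Jacobi--Anger expansion, the factor is at most $\sum_{k\equiv\ell_j\,({\rm mod}\,L)}|J_k(t)|$. By \eqref{eq-Bessel}, this is bounded by
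\[
C(1+|u|)^{-1/2}+CL^{-1/4}\sum_{1\leq i\leq C}\big(1+||u|-iL|\big)^{-1/4}.
\]
We use this for three factors and bound the others by $1$. The cube of the second term has integral $O(L^{-1/2})$ over $|u|\leq t_*$.

(b) By \eqref{eq-Bessel}, $\sum_kJ_k(u)^4\leq C(1+|u|)^{-1}\log(2+|u|)$. For $|u|\leq t_*$, only boundedly many periods contribute to the periodization, up to $O(e^{-cL})$. Since $d\geq3$, we obtain $\|e^{-iuH_0}\delta_0\|_{\ell^4}^2\leq C(1+|u|)^{-5/4}$. Minkowski's inequality gives the first claim. It also shows that the times $|u|>R/4$ contribute at most $CR^{-1/4}$ to the second. For $|u|\leq R/4$, the part of $e^{-iuH_0}\delta_0$ in $|x|>R$ has norm $O(e^{-cR})$.
\end{proof}

\subsection{Graph expansion}
For an interval $I\subset[0,T_*]$, let
\[
B_I=\eta\int_{LI}V(s)\,ds=\sum_x\omega_xA_x^I,\qquad A_x^I=\eta\int_{LI}e_x(s)\,ds .
\]
We have
\begin{equation}\label{eq-ee}
\sum_xe_x(s)e_x(s')=K(s-s')\,e^{i(s-s')H_0},
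\end{equation}
so that $\|\sum_x(A_x^I)^2\|\leq C|I|$. The noncommutative Khintchine inequality \cite{Bu} states that $\Exp\Tr(\sum\omega_xA_x)^{2k}\leq(2k-1)!!\,\Tr(\sum A_x^2)^k$ for Hermitian $A_x$. Thus
\begin{equation}\label{eq-NCK}
\|B_I\|_r\leq C_r|I|^{1/2},\qquad r<\infty .
\end{equation}

We now describe the limit of the $B_I$. Let $\cB=L^\infty(Z)$, and set
\[
\cK_S=\alpha_S\cK\alpha_{-S},\qquad\cK_I=\int_I\cK_S\,dS,\qquad\cQ_S=\cK_S-\nu .
\]
The maps $\cK_S$ are symmetric and positivity preserving, and strongly continuous in $S$ on $L^2$. We denote their kernels by $\sigma_S$. We use the $\cB$-valued semicircular system with this covariance \cite{Spe,Sh}. It consists of a von Neumann algebra $\cM\supset\cB$ with a faithful normal trace $\tau$ extending $\int_Z$, a trace preserving conditional expectation $\cE:\cM\to\cB$, and self-adjoint elements $b_I$ with $\|b_I\|\leq C|I|^{1/2}$. For $a_i\in\cB$, the moment $\cE(a_0b_{I_1}a_1\cdots b_{I_k}a_k)$ is a sum over the non-crossing pairings of the $b$'s. Each pairing is evaluated by repeatedly replacing an innermost pair $b_Iab_J$ with $\cK_{I\cap J}a$.

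Let $\cM_S$ be generated by $\cB$ and the $b_I$ with $I\subset[0,S]$. If $R,R'\in\cM_S$ and $I,J\subset[S,T_*]$, then
\begin{equation}\label{eq-Ito}
\tau(Rb_I)=0,\qquad\tau(Rb_IR'b_J)=\langle\cE R,\cK_{I\cap J}\cE R'\rangle .
\end{equation}
For polynomials $R,R'$, this holds because $b_I$ can be paired only with $b_J$. The general case follows by density.

From now on, a \emph{polynomial} $P$ is a noncommutative $*$-polynomial in finitely many $b_I$ and elements of $\fS$. Substituting $B_I$ for $b_I$ and $\op(a)$ for $a$ defines a random matrix $P_L$.

\begin{proposition}\label{pr-poly}
For every polynomial, $\Exp\,\tr P_L\to\tau(P)$.
\end{proposition}

It suffices to consider a monomial. By Wick's theorem, its expectation is a finite sum over pairings of the factors $B_I$. The amplitude of a pairing is the expectation obtained by giving each pair its own independent copy of $\omega$. We evaluate these amplitudes in the next two subsections.

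\subsection{Non-crossing graphs}
We claim that for $a\in\fS$, we have $\cK_{I\cap J}a\in\fS$ and
\begin{equation}\label{eq-cov}
\Big\|\sum_xA_x^I\op(a)A_x^J-\op(\cK_{I\cap J}a)\Big\|\to0 .
\end{equation}
By the Cauchy--Schwarz inequality, $\|\sum_xA_x^IMA_x^J\|\leq C\|M\|$. Since $\cK_{I\cap J}$ is bounded in the sup norm, uniform approximation of the $a_\xi$ reduces the claim to $a=e^{i\xi\cdot X+i\ell\cdot p}$. In this case, the sum equals $e^{i\xi\cdot x/L}f_L(\hat p)$, with
\[
f_L(p)=\eta^2\int_{LI}ds\int_{LJ}ds'\,e^{isE(p+\xi/L)-is'E(p)}\,\kappa(s,s').
\]
Substitute $s=LS$ and $s'=s-u$. By Lemma \ref{lm-free}(a) and dominated convergence, $f_L$ converges uniformly to the continuous function
\[
g\int_{I\cap J}dS\,e^{iS\xi\cdot v(p)}\int_\R du\,e^{iuE(p)}\int dq\,e^{-iuE(q)-iS\xi\cdot v(q)+i\ell\cdot q}.
\]
By Fourier inversion, this is the coefficient of $e^{i\xi\cdot X}$ in $\cK_{I\cap J}a$. This proves \eqref{eq-cov}.

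In a non-crossing pairing, we integrate out one innermost pair after another, using \eqref{eq-cov}. The errors vanish by \eqref{eq-NCK} and H\"older's inequality. Hence the amplitude converges to the corresponding term of $\tau(P)$.

\subsection{Crossing graphs}
For four intervals $I_1,\dots,I_4$ and matrices $M_1,\dots,M_4$, let
\[
{\rm Cr}(M_1,\dots,M_4)=\sum_{x,y}\tr\big(A_x^{I_1}M_1A_y^{I_2}M_2A_x^{I_3}M_3A_y^{I_4}M_4\big).
\]

\begin{lemma}\label{lm-cross}
If all $\|M_i\|\leq1$, then $|{\rm Cr}|\leq C(L^{-1}R^d+R^{-1/4})$ for every $R\geq1$.
\end{lemma}

\begin{proof}
Define $\varphi_x:L^2([0,t_*])\to\ell^2(\Lambda_L)$ by $\varphi_xf=\int f(s)e^{isH_0}\delta_x\,ds$. Then $A_x^I=\eta\,\varphi_x1_{LI}\varphi_x^*$. The operator $\varphi_x^*\varphi_y$ has the kernel $\langle\delta_x,e^{-i(s-s')H_0}\delta_y\rangle$. By Lemma \ref{lm-free},
\begin{equation}\label{eq-phi}
\|\varphi_x\|\leq C,\qquad\|\varphi_x^*\varphi_y\|_\HS^2\leq t_*\,\mu(x-y).
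\end{equation}
Consider the linear map $\mathcal F:M\mapsto(\varphi_x^*M\varphi_x)_{x\in\Lambda_L}$ between spaces of Hilbert--Schmidt operators. Put $M_y=M_1A_y^{I_2}M_2$ and $M_y'=M_3A_y^{I_4}M_4$. By cyclicity of the trace and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-CS}
|{\rm Cr}|\leq\eta^2L^{-d}\Big(\sum_y\|\mathcal FM_y\|^2\Big)^{1/2}\Big(\sum_y\|\mathcal FM_y'\|^2\Big)^{1/2}.
\end{equation}

The first sum equals $\Tr(\mathcal F^*\mathcal F\,\mathcal G)$, where $\mathcal G=\sum_y|M_y\rangle\langle M_y|$ acts on the space of matrices. The map $M\mapsto M_1MM_2$ is a contraction on that space. Therefore,
\[
\Tr\mathcal G\leq\sum_y\|A_y^{I_2}\|_\HS^2\leq CL^d,\qquad
\|\mathcal G\|_\HS^2\leq\sum_{y,y'}\big(\Tr A_y^{I_2}A_{y'}^{I_2}\big)^2\leq CL^d .
\]
Here we used $\Tr A_y^IA_{y'}^I\leq\eta^2t_*\,\mu(y-y')$ and Lemma \ref{lm-free}(b).

The $(x,x')$ block of $\mathcal F\mathcal F^*$ is the map $Y\mapsto\varphi_x^*\varphi_{x'}Y\varphi_{x'}^*\varphi_x$. By \eqref{eq-phi}, it has norm at most $C$, and Hilbert--Schmidt norm at most $t_*\mu(x-x')$. The blocks with $|x-x'|\leq R$ thus form a self-adjoint operator of norm at most $\Theta=CR^d$. The remaining blocks form an operator of Hilbert--Schmidt norm at most $Ct_*L^{d/2}R^{-1/4}$. The operators $\mathcal F\mathcal F^*$ and $\mathcal F^*\mathcal F$ have the same nonzero eigenvalues, so the min-max principle gives
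\[
\|(\mathcal F^*\mathcal F-\Theta)_+\|_\HS\leq Ct_*L^{d/2}R^{-1/4}.
\]
Consequently,
\[
\Tr(\mathcal F^*\mathcal F\,\mathcal G)\leq\Theta\,\Tr\mathcal G+\|(\mathcal F^*\mathcal F-\Theta)_+\|_\HS\|\mathcal G\|_\HS\leq CL^d\big(R^d+t_*R^{-1/4}\big).
\]
The second sum in \eqref{eq-CS} obeys the same bound, and $\eta^2t_*=gT_*$.
\end{proof}

Now take any pairing with a crossing, and select two pairs that cross. The amplitude is $\Exp\,{\rm Cr}(M_1,\dots,M_4)$, where the $M_i$ depend only on the other copies of $\omega$. By \eqref{eq-NCK}, the norms $\|M_i\|_{16}$ are bounded, and $|\Exp\,{\rm Cr}|\leq C\prod_i\|M_i\|_8$. Remove from each $M_i$ the part with singular values above a level $A$. This part has $\|\cdot\|_8\leq C/A$, so its removal changes the amplitude by $O(1/A)$. By Lemma \ref{lm-cross}, what remains is at most $CA^4(L^{-1}R^d+R^{-1/4})$. We let $L$, $R$ and $A$ tend to infinity, in this order. The amplitude tends to zero, and Proposition \ref{pr-poly} is proved.

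\subsection{Time partitioning}
For a family of random matrices and $m\in L^2(\cM,\tau)$, we write $M_L\conv m$ if
\[
\inf_P\Big(\limsup_{L\to\infty}\|M_L-P_L\|_2+\|m-P\|_2\Big)=0,
\]
where $P$ runs over polynomials. By Proposition \ref{pr-poly}, this implies $\Exp\,\tr M_L\to\tau(m)$ and $\|M_L\|_2\to\|m\|_2$. The relation is preserved by sums, adjoints, and approximation in $\limsup_L\|\cdot\|_2$. A family with the symbol $a$ satisfies $A_L\conv a$. We need two further properties.

(i) If $P=P^*$, then $e^{iP_L}\conv e^{iP}$. Indeed, the mean spectral distribution of $P_L$ converges, with all moments, to the compactly supported distribution of $P$. We may therefore approximate the exponential by polynomials.

(ii) For families bounded in operator norm, with limits in $\cM$, the relation is preserved by products. By the Weierstrass theorem, it is then preserved by continuous functions of self-adjoint families. To see the claim on products, write
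\[
M_LM_L'-P_LP_L'=M_L(M_L'-P_L')+(M_L-P_L)P_L' .
\]
The part of $P_L'$ with singular values above $\|P'\|+1$ tends to zero in $\|\cdot\|_4$, by convergence of moments, while $\|M_L-P_L\|_4$ stays bounded. So the last term has $\limsup\|\cdot\|_2$ at most $(\|P'\|+1)\limsup\|M_L-P_L\|_2$. We choose $P'$ first and then $P$.

Let $\mathcal D_j(I)$ be the partition of $I$ into $2^j$ equal intervals. Let $J_-$ and $J_+$ be the earlier and the later half of an interval $J$. We define
\[
\Sigma(p)=g\int_0^\infty J_0(u)^de^{iuE(p)}du,\qquad\text{so that}\quad\Sigma+\overline\Sigma=\nu .
\]

\begin{proposition}\label{pr-U}
For every $I=[S,S']$, there is a unitary $u(I)\in\cM_{S'}$ such that $\Omega(I)\conv u(I)$. Moreover,
\begin{equation}\label{eq-loc}
\|u(I)-(1-ib_I-y_I)\|_2\leq C|I|^{3/2},\qquad\|y_I\|_2\leq C|I|,
\end{equation}
where $y_I=|I|\Sigma+\sum_{j\geq0}\sum_{J\in\mathcal D_j(I)}b_{J_+}b_{J_-}$, and the series converges in $L^2(\cM,\tau)$.
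\end{proposition}

In the language of free stochastic calculus, $du=-i\,db\,u-\Sigma u\,dS$.

\begin{proof}
\emph{The second Duhamel term.} For $\Delta\subset[0,T_*]^2$, let
\[
Y_\Delta=\eta^2\iint_{L\Delta}V(s)V(s')\,ds\,ds'=\sum_{x,y}\omega_x\omega_yA_{xy}.
\]
By Wick's theorem and the Cauchy--Schwarz inequality, $\|Y_\Delta-\Exp Y_\Delta\|_2^2\leq2\sum_{x,y}\tr A_{xy}^*A_{xy}$. By \eqref{eq-ee},
\[
\Big|\sum_{x,y}\tr\big(e_y(r')e_x(r)e_x(s)e_y(s')\big)\Big|\leq|K(r-s)|\,|K(s'-r')| .
\]
Integrating over the four times, we obtain
\begin{equation}\label{eq-area}
\|Y_\Delta-\Exp Y_\Delta\|_2\leq C|\Delta|^{1/2}.
\end{equation}
Let $Y_I$ correspond to the triangle $\{s>s'\}\subset I^2$. Then
\[
Y_I=\sum_{j\geq0}Y^{(j)},\qquad Y^{(j)}=\sum_{J\in\mathcal D_j(I)}B_{J_+}B_{J_-}.
\]
By \eqref{eq-area}, $\|Y^{(j)}-\Exp Y^{(j)}\|_2\leq C2^{-j/2}|I|$. By \eqref{eq-NCK} and the triangle inequality, $\|Y^{(j)}-\Exp Y^{(j)}\|_{2r}\leq C_r|I|$. Interpolation gives geometric decay in $j$ in every norm $\|\cdot\|_r$. Also, $\|\Exp Y_I\|\leq C|I|$ by \eqref{eq-ee}. Hence
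\begin{equation}\label{eq-Y}
\|Y_I\|_r\leq C_r|I|,\qquad r<\infty .
\end{equation}
For fixed $j$, we have $\|\Exp Y^{(j)}\|\to0$ by \eqref{eq-cov}. By \eqref{eq-ee} and Lemma \ref{lm-free}(a), $\|\Exp Y_I-|I|\op(\Sigma)\|\to0$. Together with the geometric decay, this shows that the series for $y_I$ converges, that $Y_I\conv y_I$, and that $\|y_I\|_2\leq C|I|$.

\emph{The remainder.} We replace the truncated Duhamel series by a unitary,
\[
\Omega_0(I)=\exp\big(-iB_I-\tfrac12(Y_I-Y_I^*)\big).
\]
Note that $Y_I+Y_I^*=B_I^2$, and that $|e^{it}-1-it+t^2/2|\leq|t|^3/6$ for real $t$. Thus \eqref{eq-NCK} and \eqref{eq-Y} give
\begin{equation}\label{eq-Om0}
\|\Omega_0(I)-(1-iB_I-Y_I)\|_r\leq C_r|I|^{3/2}.
\end{equation}
Since $B_J=B_{J_+}+B_{J_-}$ and $Y_J=Y_{J_+}+Y_{J_-}+B_{J_+}B_{J_-}$, it follows that
\[
\|\Omega_0(J_+)\Omega_0(J_-)-\Omega_0(J)\|_2\leq C|J|^{3/2}.
\]
Let $\Omega_j(I)$ be the time ordered product of the $\Omega_0(J)$ with $J\in\mathcal D_j(I)$. All factors are unitary, so the errors add, and $\|\Omega_{j+1}(I)-\Omega_j(I)\|_2\leq C2^{-j/2}|I|^{3/2}$. For fixed $L$ and $\omega$, the products $\Omega_j(I)$ converge to $\Omega(I)$. Therefore, uniformly in $L$,
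\begin{equation}\label{eq-sew}
\|\Omega(I)-\Omega_j(I)\|_2\leq C2^{-j/2}|I|^{3/2}.
\end{equation}

The exponent in $\Omega_0(J)$ is approximated by $iP_L$, with self-adjoint polynomials $P$. For Hermitian $M,M'$, we have $\|e^{iM}-e^{iM'}\|_2\leq\|M-M'\|_2$, and an $L^2$-limit of unitaries in $\cM_{S'}$ is a unitary in $\cM_{S'}$. By (i) and (ii), each $\Omega_j(I)$ thus converges to a unitary. By \eqref{eq-sew}, so does $\Omega(I)$. Finally, \eqref{eq-loc} follows from \eqref{eq-Om0} and from \eqref{eq-sew} with $j=0$.
\end{proof}

By (ii), the composition law for $\Omega$ passes to $u$. We record the effect of one short time step. Let $I=[S,S+\epsilon]$, let $\beta\in\cB$ be real, and put $\Delta\beta=u(I)^*\beta u(I)-\beta$. By \eqref{eq-loc},
\[
\|u(I)-1\|_4^2=\|2-u(I)-u(I)^*\|_2\leq C\epsilon .
\]
Consequently $\|\Delta\beta\|_4\leq C\epsilon^{1/2}$ and $\|\Delta\beta-i[b_I,\beta]\|_2\leq C\epsilon$, and
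\[
\big\|\Delta\beta-i[b_I,\beta]-b_I\beta b_I+y_I^*\beta+\beta y_I\big\|_1\leq C\epsilon^{3/2}.
\]
Let $R\in\cM_S$ and $\varrho=\cE R$. By \eqref{eq-Ito}, $\tau(Ry_I)=\epsilon\,\tau(R\Sigma)$, and the same holds with $R\beta$ in place of $R$. Using \eqref{eq-Ito} for the other terms, we find
\begin{align}
\tau(R\,\Delta\beta)&=\int_IdS'\,\langle\varrho,\cQ_{S'}\beta\rangle+O(\epsilon^{3/2}),\label{eq-step1}\\
\tau\big((R\,\Delta\beta)^2\big)&=\int_IdS'\int\sigma_{S'}(dz,dz')\,\varrho(z)\varrho(z')\,(\delta\beta)^2+O(\epsilon^{3/2}).\label{eq-step2}
\end{align}
The errors are uniform for bounded $\|R\|$ and $\|\beta\|$.

\subsection{The Hamilton--Jacobi equation}
Let
\[
\tphi_j=\alpha_{T_j}\sum_k\lambda_{jk}1_{C_{jk}},\qquad\widetilde\vartheta_j=\alpha_{T_j}\sum_k\vartheta_{jk}1_{C_{jk}}.
\]
By \eqref{eq-Egorov}, $\widetilde c_j\conv e^{\tphi_j/2+i\widetilde\vartheta_j}$. We define invertible elements $w_S\in\cM_S$, starting from the value $1$. Between measurement times we set $w_{S'}=u([S,S'])w_S$, and at these times $w_{T_j+}=e^{\tphi_j/2+i\widetilde\vartheta_j}w_{T_j-}$. For real $\phi\in\cB$, let
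\[
\Psi_S(\phi)=\tau(\log\mathcal D),\qquad\mathcal D=1-\Fin+\sqrt{\Fin}\,w_S^*e^\phi w_S\sqrt{\Fin}.
\]
The operators $\mathcal D^{\pm1}$ are bounded, uniformly for bounded $\phi$. By \eqref{eq-W}, Proposition \ref{pr-U} and (ii),
\begin{equation}\label{eq-lim}
\Exp\Psi_L(\lambda,\vartheta)\to\Psi_{T_n+}(0).
\end{equation}
Since $\cB$ is commutative, we have
\begin{equation}\label{eq-jump}
\Psi_{0-}(\phi)=\int_Z\log(1-\Fin+\Fin e^\phi),\qquad\Psi_{T_j+}(\phi)=\Psi_{T_j-}(\phi+\tphi_j),
\end{equation}
where $0-$ refers to the initial value $w=1$.

Put $R=w_S\sqrt{\Fin}\,\mathcal D^{-1}\sqrt{\Fin}\,w_S^*$. Then $0\leq e^{\phi/2}Re^{\phi/2}\leq1$. The function $\Psi_S$ is smooth on real $L^\infty$, with gradient and Hessian
\begin{equation}\label{eq-grad}
G_S(\phi)=e^\phi\cE R\in[0,1],\qquad G_S'(\phi)\psi=\psi\,G_S(\phi)-e^\phi\cE(Re^\phi\psi R).
\end{equation}
On bounded subsets of $L^\infty$, all derivatives are bounded, and the symmetric operator $G_S'(\phi)$ is also bounded on $L^2$. Between measurement times, $w_S$ is continuous in $L^2$, and so are $G_S(\phi)$ and $G_S'(\phi)\psi$.

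Let $\cH_S$ be defined like $\cH$, with $\sigma_S$ in place of $\sigma$.

\begin{proposition}\label{pr-HJ}
Between measurement times, $\partial_S\Psi_S(\phi)=\cH_S(G_S(\phi),\phi)$.
\end{proposition}

\begin{proof}
Passing from $S$ to $S+\epsilon$ replaces $\beta=e^\phi$ by $\beta+\Delta\beta$ in $\mathcal D$. Along the segment between these two positive operators, $\mathcal D$ stays uniformly invertible. Taylor's formula gives
\[
\Psi_{S+\epsilon}(\phi)-\Psi_S(\phi)=\tau(R\,\Delta\beta)-\tfrac12\tau\big((R\,\Delta\beta)^2\big)+O(\|\Delta\beta\|_3^3).
\]
We insert \eqref{eq-step1} and \eqref{eq-step2}, and let primes denote evaluation at $z'$. Then
\begin{align*}
\partial_S\Psi_S(\phi)&=\int\sigma_S\,\big(\varrho\,(\beta'-\beta)-\tfrac12\varrho\varrho'(\beta'-\beta)^2\big)\\
&=\int\sigma_S\;\varrho\beta\,(1-\varrho'\beta')\Big(\frac{\beta'}\beta-1\Big).
\end{align*}
The second equality uses the symmetry of $\sigma_S$. Since $\varrho\beta=G_S(\phi)$, this is the claim. The right side is continuous in $S$, so the one-sided derivative is a derivative.
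\end{proof}

\subsection{The variational formula}
We work with the co-moving paths $\tF_S=\alpha_SF_S$. The integrand of the action becomes $\sup_\phi\{\langle\phi,\partial_S\tF_S\rangle-\cH_S(\tF_S,\phi)\}$, and $\lambda\cdot\mathbf m(F)=\sum_j\langle\tphi_j,\tF_{T_j}\rangle$. The $F$-gradient of $\cH_S$ is
\begin{equation}\label{eq-dF}
\partial_F\cH_S(F,\phi)(z)=\int\sigma_S(z,dz')\,\big[(1-F')(e^{\phi'-\phi}-1)-F'(e^{\phi-\phi'}-1)\big],
\end{equation}
where $\sigma_S(z,dz')$ is the transition kernel of $\cK_S$.

Given any path, we solve backward in time
\begin{equation}\label{eq-char}
\begin{gathered}
-\partial_S\phi_S=\partial_F\cH_S\big(\tfrac12(\tF_S+G_S(\phi_S)),\,\phi_S\big),\\
\phi_{T_n+}=0,\qquad\phi_{T_j-}=\phi_{T_j+}+\tphi_j .
\end{gathered}
\end{equation}
A bounded solution exists. To see this on one interval between measurements, let $M$ be the sup norm of the terminal value. On the right side, replace $\phi$ by its truncation to $[-M,M]$. The resulting vector field is bounded in $L^\infty$, Lipschitz in $L^2$, and continuous in $S$. Its argument $\frac12(\tF+G)$ lies in $[0,1]$. By \eqref{eq-dF}, the field is therefore nonpositive where $\phi\geq M$, and nonnegative where $\phi\leq-M$. Hence $\|(|\phi_S|-M)_+\|_{L^2}$ stays zero, and the truncation is inactive. The solution is Lipschitz in $L^\infty$ and $C^1$ in $L^2$, which justifies the chain rules below.

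Because $\cH_S$ is quadratic in $F$,
\[
\cH_S(\tF,\phi)-\cH_S(G,\phi)=\big\langle\partial_F\cH_S(\tfrac12(\tF+G),\phi),\,\tF-G\big\rangle .
\]
With Proposition \ref{pr-HJ} and \eqref{eq-char}, this gives
\[
\frac d{dS}\big(\langle\phi_S,\tF_S\rangle-\Psi_S(\phi_S)\big)=\langle\phi_S,\partial_S\tF_S\rangle-\cH_S(\tF_S,\phi_S).
\]
By \eqref{eq-jump}, the bracket on the left jumps by $-\langle\tphi_j,\tF_{T_j}\rangle$ at time $T_j$. Integrating, we get
\begin{equation}\label{eq-verif}
\begin{aligned}
\lambda\cdot\mathbf m(F)-\Psi_{T_n+}(0)={}&\langle\phi_{0-},F_0\rangle-\Psi_{0-}(\phi_{0-})\\
&+\int_0^{T_n}\big(\langle\phi_S,\partial_S\tF_S\rangle-\cH_S(\tF_S,\phi_S)\big)\,dS .
\end{aligned}
\end{equation}
The relative entropy in $\cI$ is the Legendre transform of $\Psi_{0-}$. So the right side is at most $\cI(F)$, for every path.

To obtain equality, solve \eqref{eq-char} with $G_S(\phi_S)$ in place of $\frac12(\tF_S+G_S(\phi_S))$. The same existence proof applies. Put $\tF_S=G_S(\phi_S)$. This function is continuous at the times $T_j$, by \eqref{eq-jump}. Differentiating the integrated form of Proposition \ref{pr-HJ} in $\phi$, and using the symmetry of $G_S'$, we find
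\[
\partial_SG_S(\phi)=\partial_\phi\cH_S+G_S'(\phi)\,\partial_F\cH_S .
\]
Therefore $\partial_S\tF_S=\partial_\phi\cH_S(\tF_S,\phi_S)$. In particular, $\tF$ defines a path, and $\phi_S$ solves \eqref{eq-char} for this path. Since $\cH_S$ is convex in $\phi$, the supremum in the action is attained at $\phi_S$. Likewise, $F_0=G_{0-}(\phi_{0-})$ gives equality in the initial term. So the right side of \eqref{eq-verif} equals $\cI(F)$.

We conclude that $\Psi_{T_n+}(0)=\Psi(\lambda)$, for every $\vartheta$, and that the maximum in \eqref{eq-main} is attained. With \eqref{eq-lim}, this proves \eqref{eq-goal} and hence \eqref{eq-main}.

The expression $\Psi_{T_n+}(0)$ is finite and smooth in $\lambda\in\R^{nm}$. The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} thus gives the full large deviation principle with rate $\Psi^*$. It remains to compare $\Psi^*$ with $\mathcal J(\mathbf a)=\inf\{\cI(F):\mathbf m(F)=\mathbf a\}$. By \eqref{eq-main}, $\mathcal J\geq\Psi^*$. If $F$ is a maximizer for $\lambda$, then $\mathbf m(F)$ is a subgradient of $\Psi$ at $\lambda$, and so equals $\nabla\Psi(\lambda)$. Hence $\mathcal J=\Psi^*$ on the range of $\nabla\Psi$. This range contains the relative interior of the domain of $\Psi^*$. At the other points of the domain, $\Psi^*$ is the limit of its values along segments from the relative interior \cite[Theorems 7.5, 23.4, 23.5]{Ro}. Thus $\Psi^*$ is the lower semicontinuous envelope of $\mathcal J$, and Theorem \ref{thm-1} is proved.

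\section{Proof of Theorem \ref{thm-2}}

We use the objects of the previous section without measurements. Thus $w_S=u_S:=u([0,S])$, and at $\phi=0$ the operator $R$ becomes $\gamma_S=u_S\Fin u_S^*$.

\subsection{The mean}
For real $\ta\in\cB$, let $\ta_S$ solve $\partial_S\ta_S=-\cQ_S\ta_S$ with $\ta_T=\ta$. For $S\leq T$ and $R\in\cM_S$, we claim that
\begin{equation}\label{eq-Markov}
\tau\big(R\,u([S,T])^*\,\ta\,u([S,T])\big)=\tau(R\,\ta_S).
\end{equation}
Indeed, by \eqref{eq-step1}, the function $S'\mapsto\tau\big(u([S,S'])R\,u([S,S'])^*\,\ta_{S'}\big)$ has increments $O(\epsilon^{3/2})$ over steps of length $\epsilon$. It is therefore constant.

If $\ta=\alpha_Ta$, then $\alpha_{-S}\ta_S=e^{(T-S)(v\cdot\nabla_X+\cQ)}a$. Taking $S=0$ and $R=\Fin$ in \eqref{eq-Markov}, we see that $\cE\gamma_T=\tF_T=\alpha_TF_T$, where $F_T$ solves \eqref{eq-Boltz}. By Proposition \ref{pr-U},
\[
\widehat A_j\conv\widehat a_j:=u_{T_j}^*(\alpha_{T_j}a_j)u_{T_j}.
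\]
With the concentration bound of Section \ref{ss-red}, this proves the first assertion.

\subsection{The covariance}
We expand the logarithm of the determinant \eqref{eq-det} for $A=\prod_je^{iL^{-d/2}\widehat A_j}$. The first order terms cancel against the centering of the $\zeta_j$, and
\[
\log\rho_0\big(e^{i\zeta_1}\cdots e^{i\zeta_n}\big)=-\frac12\sum_jc_{jj}-\sum_{j<k}c_{jk}+O(L^{-d/2}),
\]
where $c_{jk}=\tr\gamma_0\widehat A_j(1-\gamma_0)\widehat A_k$. Almost surely, $c_{jk}$ converges to $\tau(\Fin\widehat a_j(1-\Fin)\widehat a_k)$.

By \eqref{eq-grad}, the Hessian of $\Psi_S$ at zero is the symmetric form
\[
\cV_S(a,a')=\tau(\gamma_Saa')-\tau(\gamma_Sa\gamma_Sa').
\]
Let $\ta_{j,S}=\alpha_Sa_{j,S}$. For $T_j\leq T_k$, we apply \eqref{eq-Markov} on $[T_j,T_k]$. It shows that both $c_{jk}$ and $c_{kj}$ converge to $\cV_{T_j}(\ta_{j,T_j},\ta_{k,T_j})$.

Next, expand Proposition \ref{pr-HJ} to second order at $\phi=0$. The part of $\cH_S(F,\phi)$ that is linear in $\phi$ is $\langle F,\cQ_S\phi\rangle$. Hence
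\[
(\partial_S\cV_S)(a,a)=2\cV_S(a,\cQ_Sa)+\int\sigma_S\,\tF_S(z)(1-\tF_S(z'))\,(\delta a)^2 .
\]
Along a solution of the backward equation, the first term cancels:
\begin{equation}\label{eq-var}
\frac d{dS}\cV_S(\ta_S,\ta_S)=\int\sigma_S\,\tF_S(z)(1-\tF_S(z'))\,(\delta\ta_S)^2 .
\end{equation}
Since $\cV_0(a,a)=\int_Z\Fin(1-\Fin)a^2$, integration and polarization give the limit $\mathcal C_{jk}$. This proves Theorem \ref{thm-2}.

\section{Proof of Theorem \ref{thm-3}}

\subsection{Macroscopic regions}
Let $\chi_D$ be the projection onto the sites with $x/L\in D$. It has the symbol $1_D$. The restricted state is quasifree, so
\[
S_{L,T}(D)=\Tr h\big(\chi_DU_{LT}\gamma_0U_{LT}^*\chi_D\big).
\]
Put $\pi_D=\alpha_T1_D\in\cB$. Approximate $h$ uniformly by polynomials, and apply Proposition \ref{pr-U} and the concentration bound. Almost surely, $L^{-d}S_{L,T}(D)$ converges to $\tau(h(\pi_D\gamma_T\pi_D))$. For the same cell, the proof of Theorem \ref{thm-1} gives
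\[
\Psi_{T,D}(\lambda)=\tau\log\big(1+(e^\lambda-1)\pi_D\gamma_T\pi_D\big).
\]
Formula \eqref{eq-ent} now follows from the spectral theorem and the identity
\[
h(f)=\int_0^\infty\frac{\log(1-f+fe^\lambda)+\log(1-f+fe^{-\lambda})}{4\sinh^2(\lambda/2)}\,d\lambda,\qquad0\leq f\leq1,
\]
whose integrand is nonnegative. This is the relation of Klich and Levitov \cite{KL} between entropy and counting statistics. To verify it, integrate by parts and set $y=e^\lambda$. The integral becomes
\[
f(1-f)\int_1^\infty\Big(\frac1{1-f+fy}+\frac1{f+(1-f)y}\Big)\frac{dy}y=h(f).
\]

\subsection{Small cells}
Let $\gamma^{(k)}=\sum_{D\in\mathcal P_k}\pi_D\gamma_T\pi_D$. Then $\sum_Ds_T(D)=\tau(h(\gamma^{(k)}))$. By polynomial approximation of $h$, it suffices to prove that $\|\gamma^{(k)}-\tF_T\|_2\to0$. Since $\cE\gamma_T=\tF_T$,
\[
\|\pi_D(\gamma_T-\tF_T)\pi_D\|_2^2=\int_Z\pi_D\tF_T(1-\tF_T)-\cV_T(\pi_D,\pi_D).
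\]
We evaluate the right side along the backward solution $\ta_S$ with $\ta_T=\pi_D$. Using \eqref{eq-var}, $\partial_S\tF_S=\cQ_S\tF_S$ and the symmetry of $\sigma_S$, we find
\[
\frac d{dS}\Big(\int_Z\ta_S^2\,\tF_S(1-\tF_S)-\cV_S(\ta_S,\ta_S)\Big)=\int\sigma_S\,\ta_S(z)\,\ta_S(z')\,(\delta\tF_S)^2 .
\]
The bracket vanishes at $S=0$.

Let $(X_s,p_s)$ be the Markov process with generator $v\cdot\nabla_X+\cQ$, and let $(X_s',p_s')$ be an independent copy. Then $\alpha_{-S}\ta_S(z)$ is the probability that $X_{T-S}\in D$, starting from $z$. Summing over the cubes and using $|\delta\tF_S|\leq1$, we obtain
\[
\|\gamma^{(k)}-\tF_T\|_2^2\leq\int\sigma(dz,dz')\,\Exp_{z,z'}\int_0^T1\{X_s,X_s'\text{ lie in the same cube of }\mathcal P_k\}\,ds .
\]
By Fatou's lemma, the upper limit as $k\to\infty$ is at most the same expression with the indicator of $\{X_s=X_s'\}$.

The function $X_s-X_s'$ is piecewise linear. At almost every time when it vanishes, we therefore have $v(p_s)=v(p_s')$. Under $\sigma$, and given their common energy, $p$ and $p'$ are independent and distributed according to the microcanonical measure on the energy shell. The jump process preserves this measure, which has no atoms at regular energies. Since $v$ is finite-to-one, the event $v(p_s)=v(p_s')$ has probability zero for every $s$. Hence $\|\gamma^{(k)}-\tF_T\|_2\to0$. This proves \eqref{eq-H} and completes the proof of Theorem \ref{thm-3}.

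\end{document}
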